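\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A discontinuous extinction transition in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an attractive probabilistic cellular automaton on $\Z$, with four states, finite range and a uniformly positive death probability, whose extinction transition is discontinuous. Such transitions were conjectured to be impossible in one dimension. In our automaton, two species follow oriented percolation with opposite drifts and multiply when they meet. The stationary density is the probability that one of two players wins a game on the percolation configuration. We prove that it is positive exactly when $p\geq p_c$, where $p_c$ is the critical parameter of oriented percolation. We also prove that, slightly below $p_c$, the density stays bounded away from zero for a time that is exponential in a power of $1/(p_c-p)$.
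\end{abstract}

\section{Introduction}
Many random growth models on $\Z$ have an empty configuration that they can never leave, and a parameter above which a second stationary state, of positive density, appears. The basic examples are the contact process and oriented percolation read row by row. For both, the density vanishes at the critical parameter \cite{BG90}, so the transition is continuous.When particles need each other in order to reproduce, mean-field equations predict instead that the density jumps. Dickman and Tom\'e \cite{DT91} reported such a jump in simulations of a one-dimensional model, but larger simulations later found a continuous transition \cite{Hin00,Par09}. Hinrichsen \cite{Hin00} conjectured that this is the general rule: in one dimension, a short-range system whose active phase fluctuates cannot have a discontinuous transition. The reasoning is that such a phase contains vacant intervals of every length. At the transition neither phase is favoured, so the two ends of a long vacant interval should move like unbiased random walks, with no surface tension to pull them together. Vacant intervals should then pile up and destroy the active phase.

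The question can be made precise as follows. Consider a translation-invariant probabilistic cellular automaton on $\Z$, with finitely many states and finite range. Assume that it is attractive, meaning monotone for a partial order on the states, and that the empty configuration is absorbing. Assume also that at each step every site is emptied with a probability bounded away from zero, whatever its neighbours. This last condition is what makes the active phase fluctuate. If the transition probabilities increase continuously with a parameter, must the density of the largest stationary state vanish at the threshold? The aim of this paper is to show that it need not.

\subsection{Results}
We begin by describing the automaton. Fix an integer $M\geq 1$ and $p\in[0,1]$. Each site of $\Z$ can hold one \emph{right-mover} and one \emph{left-mover}. A time step has two parts. First, every particle that has a particle of the other species at distance less than $3M$ places particles of its own species on all sites at distance less than $M$ from itself. Then every right-mover, at $x$ say, disappears and leaves a child at each of $x+M$ and $x+2M$, independently with probability $p$. Left-movers do the same with $x-M$ and $x-2M$. Particles of one species that land on the same site merge.

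Let $\rho_t(p)$ be the density of right-movers at time $t$ when all sites are initially full, and let $\rho(p)$ be its limit as $t\to\infty$. Let $p_c$ be the critical parameter of oriented bond percolation on $\Z^2$. Our main result, which combines Theorems \ref{t.extinction} and \ref{t.survival}, is that for every large enough $M$,
\begin{equation}\label{e.main}
\rho(p)=0\quad\text{for all }p<p_c,\qquad\text{and}\qquad \rho(p_c)>0 .
\end{equation}
To our knowledge, this is the first proof of a jump in the class described above. Theorem \ref{t.metastable} shows that below $p_c$ the active phase is metastable: the density remains larger than a fixed constant until time $\exp((p_c-p)^{-\alpha})$, for some $\alpha>0$. By contrast, every finite population dies out at $p_c$ (Proposition \ref{p.finite}). The automaton can also be written with two states per site, if odd sites use the mirror image of the rule of even sites (Remark \ref{r.binary}).

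Hinrichsen's conjecture is not a formal statement, and it sets aside systems with conservation laws, long-range interactions, macroscopic currents or special boundary conditions. Our automaton has finite range, lives on the whole line and has no locally conserved quantity. It is mirror symmetric, so the net flux of particles is zero. Each species taken alone does drift, and the proof uses this in an essential way. The heuristic fails because, at $p_c$, the two ends of a vacant interval interact at any distance through critical clusters.

Our starting point comes from the literature on games. Sep\'ulveda and Ziliotto \cite{SZ24} studied a zero-sum game on a percolation configuration whose value equals $1$ exactly when $p\geq p_c$. At $p_c$ every open oriented path is finite, but their Player 2 still wins, by moving from one open crossing to a longer one along a sequence of dyadic scales. He can do so because critical crossings are thin, as proved by Duminil-Copin, Tassion and Teixeira \cite{DTT18}. We take this strategy from \cite{SZ24}, together with the coupling that extends it slightly below $p_c$. In their game Player 2 may walk on closed edges, at a cost that is negligible on average. In the game attached to our automaton he can never use a closed edge, and he needs another way to change crossings. For an earlier link between games and cellular automata, see \cite{HMM19}.

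On the probabilistic side, the closest work is that of Toninelli, Biroli and Fisher \cite{TBF06} and Toninelli and Biroli \cite{TB08}. They obtained a jump in two-dimensional bootstrap percolation by interlocking thin critical crossings in two directions, and we borrow the idea of using two directions. Their rules look both ways along each direction, so no axis can serve as time and the model is not a one-dimensional automaton (see \cite{Har22} for this correspondence). Bezuidenhout and Gray \cite{BG94} proved that critical attractive spin systems die out from finite sets, which does not decide the behaviour of the stationary density. G\'acs \cite{Gac01} built a non-ergodic one-dimensional automaton with positive noise, which is not attractive and has a very large alphabet. Toom \cite{Too04} obtained a jump for a one-dimensional process in which sites themselves are deleted. Finally, our model is a relative of the symbiotic contact process \cite{OSD12,DY20}, in which the two species have no drift.

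\subsection{Overview of the proofs}
The subcritical regime is the easier one. A right-mover only ever creates right-movers that move to the right, and likewise on the left. Hence, once a long interval is vacant, the right-movers that enter it from the left find no left-movers there. They evolve as subcritical percolation and die, and the interval grows forever.

At $p_c$, we use that a species on its own splits into $M$ independent copies of oriented percolation, one for each residue modulo $M$. We call these copies \emph{lanes}. When a cluster of right-movers crosses the path of a left-mover, it is copied into every lane, and so receives $M$ independent futures. The box-crossing property gives each future a probability of success that does not depend on the scale. For large $M$, one of them is then very likely to succeed. This resembles the ``go with the winners'' method \cite{AV94}.

It remains to supply the left-movers. Here the thinness of critical crossings is used: a box of height $n$ and width $n$ contains a power of $n$ disjoint columns, any one of which may provide the required path. The two species can therefore sustain each other at scale $n$, up to a probability that is stretched exponentially small in $n$. We prove that they can also pass from scale $2^k$ to scale $2^{k-1}$, and the errors are summable in $k$. Read backwards in time, this is a strategy for Player 2 that uses longer and longer crossings.

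Section \ref{s.prelim} collects the facts on oriented percolation that we need, and Section \ref{s.model} defines the automaton and the game. The two halves of \eqref{e.main} are proved in Sections \ref{s.extinction} and \ref{s.survival}. Section \ref{s.meta} treats metastability, and Section \ref{s.persp} lists some questions.

\section{Preliminaries on oriented percolation}\label{s.prelim}
Let $\LL=\{(y,s)\in\Z^2: y+s\text{ even}\}$, with oriented edges from $(y,s)$ to $(y\pm1,s+1)$. Under $\P_p$, edges are open independently with probability $p$. Paths always follow the orientation. We use freely the Harris inequality, which says that increasing events are positively correlated.

\begin{theorem}\label{t.classical}
The following statements hold.
\begin{enumerate}
\item[(i)] For $p<p_c$, there are $C_p,\gamma_p>0$ such that a given vertex is the end of an open path of length $n$ with probability at most $C_pe^{-\gamma_pn}$.
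\item[(ii)] At $p_c$, almost surely no infinite open path starts from the origin.
\item[(iii)] There are $q<1$ and $C,\gamma>0$ with the following property. In site percolation on $\LL$ with parameter $q$, for every finite set $S$ of vertices at the same height, the probability that no infinite open path starts in $S$ is at most $Ce^{-\gamma|S|}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Item (i) is in \cite[Section 7]{Dur84}, up to reversing the edges. Item (ii) is due to \cite{BG90}; see also \cite{DTT18}. The analogue of (iii) for supercritical bond percolation is in \cite[Section 10]{Dur84}. To pass to sites, declare a vertex open when at least one of its two outgoing edges is open.
\end{proof}

\begin{theorem}[\cite{LSS97}]\label{t.lss}
For all $\Lambda\geq1$ and $q<1$ there is $\delta>0$ such that every $\Lambda$-dependent sequence of $\{0,1\}$-valued variables, each equal to $1$ with probability at least $1-\delta$, stochastically dominates an i.i.d.\ Bernoulli sequence of parameter $q$.
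\end{theorem}

A \emph{crossing} of a box is an open path inside the box joining two opposite sides. Let $V(m,n)$ and $H(m,n)$ be the $\P_{p_c}$-probabilities that $[0,m]\times[0,n]$ has a crossing from bottom to top, and from left to right, respectively.

\begin{theorem}[Theorems 1.2 and 1.3 of \cite{DTT18}, and the comment following them]\label{t.dtt}
There are $c,\varepsilon\in(0,1)$ and positive integers $w_n\leq n^{1-\varepsilon}/c$ such that, for all large $n$,
\[
H(3w_n,n)\geq c,\qquad V(w_n,3n)\geq c,\qquad V(3w_n,n)\leq 1-c .
\]
\end{theorem}

We need two standard consequences of planarity.

\begin{lemma}\label{l.switch}
Suppose that a box is crossed from left to right and from right to left. If $P$ and $P'$ are vertical crossings of the box, then an open path in the box joins the start of $P$ to the end of $P'$.
\end{lemma}
\begin{proof}
At a given height, the horizontal distance between two paths is even, and it changes by at most $2$ at each step. Hence two paths cannot exchange sides without meeting. If $P$ meets $P'$, we are done. Otherwise, say that $P$ stays to the left of $P'$. The left-right crossing meets $P$, and meets $P'$ afterwards.
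\end{proof}

\begin{corollary}\label{c.glue}
For every large even $n$ and every $j\geq1$,
\[
H(2jw_n,jn)\geq c^{2j}\qquad\text{and}\qquad V(w_n,jn)\geq c^{3j}.
\]
Moreover, there is an even integer $\Lambda\geq6$ such that $3/\Lambda\leq w_{2n}/w_n\leq\Lambda/3$ for all large $n$.
\end{corollary}
\begin{proof}
Write $w=w_n$. For the first bound, ask for left-right crossings of $[2lw,(2l+3)w]\times[ln,(l+1)n]$ for $0\leq l<j$, and for vertical crossings of $[(2l+2)w,(2l+3)w]\times[ln,(l+2)n]$ for $0\leq l<j-1$. These paths can be concatenated, and each exists with probability at least $c$.

For the second bound, ask for vertical crossings of $[0,w]\times[2ln,(2l+3)n]$ for $0\leq l<j$, and for horizontal crossings in both directions of $[0,w]\times[2ln,(2l+1)n]$ for $1\leq l<j$. Each has probability at least $c$; for right-left crossings, reflect the box of width $2w$. Lemma \ref{l.switch} joins them.

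Finally, let $\Lambda$ be a multiple of $6$ with $(1-c)^{\Lambda/3}<c$. Suppose that $\{n',n''\}=\{n,2n\}$ and $w_{n'}>(\Lambda/3)w_{n''}$. The box $[0,3w_{n'}]\times[0,n']$ then contains $\Lambda/3$ disjoint columns with bases $[2lw_{n''},(2l+1)w_{n''}]$. Since $n'\leq3n''$, each is crossed vertically with probability at least $c$. Thus $V(3w_{n'},n')>1-c$, contrary to Theorem \ref{t.dtt}.
\end{proof}

\section{The automaton and its game}\label{s.model}
From each $(x,t)\in\Z^2$, draw two \emph{right edges}, to $(x+M,t+1)$ and $(x+2M,t+1)$, and two \emph{left edges}, to $(x-M,t+1)$ and $(x-2M,t+1)$. All edges are open independently with probability $p$.

A configuration is a pair $(A,B)$ of subsets of $\Z$, the positions of right-movers and of left-movers. A point of $A$ is \emph{paired} if it lies at distance less than $3M$ from $B$, and conversely. Let $\widetilde A$ be the union of $A$ and of all sites at distance less than $M$ from a paired point of $A$. Define $\widetilde B$ in the same way. The dynamics is
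\begin{align*}
A_{t+1}&=\{x:\text{ an open right edge goes from }\widetilde A_t\times\{t\}\text{ to }(x,t+1)\},\\
B_{t+1}&=\{x:\text{ an open left edge goes from }\widetilde B_t\times\{t\}\text{ to }(x,t+1)\}.
\end{align*}
Given $(A_t,B_t)$, the sites are updated independently, and each looks at distance less than $6M$. The update is increasing in $(A_t,B_t)$ and in the set of open edges. Every site is emptied with probability at least $(1-p)^4$. The law of the dynamics is invariant under translations, and under reflections combined with the exchange of the two species.

Starting from $(A_0,B_0)=(\Z,\Z)$, set $\rho_t(p)=\P_p(0\in A_t)$. By attractiveness, $\rho_t(p)$ is nonincreasing in $t$, and its limit $\rho(p)$ is the density of either species in the largest stationary state.

Each right-mover $x\in A_{t+1}$ has a \emph{parent} $x'\in A_t$ such that
\begin{equation}\label{e.parent}
1\leq x-x'<3M,\quad\text{and either $x'$ is paired or $(x',t)\to(x,t+1)$ is an open right edge.}
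\end{equation}
The symmetric statement holds for left-movers.

Tracing the parents back in time gives a game, played with full knowledge of the edges. A token occupies a position $(x,t,+)$ or $(x,t,-)$. From $(x,t,+)$, a stage is played as follows.
\begin{itemize}
\item Player 2 chooses an open right edge from some $(x',t-1)$ to $(x,t)$. If there is none, he loses.
\item He either moves the token to $(x',t-1,+)$, or proposes two positions $(x'',t-1,+)$ and $(z,t-1,-)$ with $|x''-x'|<M$ and $|z-x''|<3M$. In the second case, Player 1 moves the token to one of the two.
\end{itemize}
From $(x,t,-)$, the rules are the same with left edges and opposite signs. Player 2 wins if the play never ends.

\begin{proposition}\label{p.game}
The probability that Player 2 has a winning strategy from $(0,0,+)$ is $\rho(p)$.
\end{proposition}
\begin{proof}
Start the automaton from $(\Z,\Z)$ at time $t-n$. By induction on $n$, Player 2 can be sure to complete $n$ stages from $(x,t,+)$ if and only if $x\in A_t$, and from $(x,t,-)$ if and only if $x\in B_t$. He has finitely many options at each stage, so he can win if and only if he can complete $n$ stages for every $n$.
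\end{proof}

\begin{remark}\label{r.binary}
Put $\eta(2x)=\mathbf 1_{x\in A}$ and $\eta(2x+1)=\mathbf 1_{x\in B}$. This turns the model into an attractive finite-range automaton on $\{0,1\}^\Z$. It is invariant under $z\mapsto z+2$ and $z\mapsto-1-z$, which generate a transitive group of isometries of $\Z$.
\end{remark}

\section{Extinction below $p_c$}\label{s.extinction}
This section proves the first half of \eqref{e.main}. In terms of the game, Player 1 steers the token towards a long interval in which all edges are closed.

\begin{theorem}\label{t.extinction}
Let $M\geq1$ and $p<p_c$. Almost surely, for every initial configuration, each site is empty from some time on. In particular, $\rho(p)=0$.
\end{theorem}
\begin{proof}
For an integer $N\geq24M$, set
\[
\mathcal C=\{(x,t): t\geq1,\ |x|\leq(N+t)/2\},\qquad \ell(t)=\Big\lceil\frac{N+t}{20M}\Big\rceil .
\]
Let $G_1$ be the event that all edges arriving in $[-N-1,N+1]\times\{1\}$ are closed. Let $G_2$ be the event that no $(x,t)\in\mathcal C$ with $t-\ell(t)\geq1$ is the end of an open path made of $\ell(t)$ right edges, or of $\ell(t)$ left edges. These events are independent. The right edges form $M$ disjoint copies of $\LL$, and so do the left edges. Hence, by Theorem \ref{t.classical}(i),
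\[
\P_p(G_2^c)\leq\sum_{t\geq1}2(N+t+1)\,C_pe^{-\gamma_p\ell(t)}<1
\]
for large $N$. We fix such an $N$, so that $G_1\cap G_2$ has positive probability.

\begin{claim}
On $G_1\cap G_2$, the cone $\mathcal C$ contains no particle.
\end{claim}
\begin{proof}
Suppose otherwise, and let $t\geq2$ be the first time at which it does. By symmetry we may assume that the particle is a right-mover. Let $x_1,\dots,x_t$ be the positions of its ancestors and of itself. By \eqref{e.parent} we have $x_1\leq x_t-(t-1)\leq N+1$, and $G_1$ then forces $x_1<-(N+1)$.

Steps are shorter than $3M<N$, so before time $t$ no line of descent passes from one side of $\mathcal C$ to the other. Let $s<t$. The ancestor $x_s$ lies to the left of $\mathcal C$, and so does any left-mover at distance less than $3M$ from it. Such a left-mover descends from one that was below $-(N+1)$ at time $1$, and is therefore below $-(N+s)$. It follows that
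\begin{equation}\label{e.far}
x_s<-(N+s)+3M\qquad\text{if $s=1$ or if $x_s$ is paired.}
\end{equation}
On the other hand, $N\geq24M$ gives $(3M+1)\ell(t)+3M\leq(N+t)/2$. For $s\geq t-\ell(t)$, we get
\[
x_s\geq-\frac{N+t}2-3M\ell(t)\geq-(N+t)+\ell(t)+3M\geq-(N+s)+3M .
\]
By \eqref{e.far}, we have $t-\ell(t)>1$, and none of the last $\ell(t)$ ancestors is paired. By \eqref{e.parent}, the last $\ell(t)$ steps follow open right edges. This contradicts $G_2$.
\end{proof}

The edges are ergodic under horizontal translations, so almost surely some translate of $G_1\cap G_2$ occurs. The corresponding cone contains every site from some time on.
\end{proof}

\begin{proposition}\label{p.finite}
At $p=p_c$, every finite configuration dies out almost surely.
\end{proposition}
\begin{proof}
By \eqref{e.parent}, after a finite time every right-mover is more than $3M$ to the right of every left-mover, and this remains true. From then on no particle is paired, and Theorem \ref{t.classical}(ii) applies to each of the finitely many particles.
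\end{proof}

\section{Survival at $p_c$}\label{s.survival}
We now prove the second half of \eqref{e.main}. By Proposition \ref{p.game}, it says that Player 2 wins with positive probability at $p_c$.

\begin{theorem}\label{t.survival}
There is $M_0$ such that $\rho(p_c)>0$ for every $M\geq M_0$.
\end{theorem}

With the constants of Theorem \ref{t.dtt} and Corollary \ref{c.glue}, set
\[
W_k=w_{2^k},\qquad T_k=\Lambda2^k,\qquad R_k=[-\Lambda W_k,\Lambda W_k]\times[0,T_k],\qquad c_0=\tfrac12c^{9\Lambda},\qquad\kappa=\tfrac12c_0^4 .
\]
None of these depends on $M$. Throughout, $k$ is assumed to be larger than a threshold that may depend on $M$.

For later use in Section \ref{s.meta}, we allow any $p\in[p_c-8^{-k},p_c]$ at scale $k$. The box $R_k$ has at most $6\Lambda^24^k$ edges. The monotone coupling therefore shows that, for any event $E$ determined by $M$ copies of $R_k$,
\begin{equation}\label{e.tv}
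|\P_p(E)-\P_{p_c}(E)|\leq6\Lambda^2M2^{-k}.
\end{equation}

\subsection*{Step 1: Seeds in a single lane}
We first define a class of sets that critical percolation reproduces with a probability independent of the scale.

\begin{definition}
For $S\subset\Z$, let $\pi_k(S)$ be the $\P_{p_c}$-probability that $[0,W_k]\times[0,T_k]$ has a vertical crossing starting in $2S\times\{0\}$. We call $S$ a \emph{$k$-seed} if $\pi_k(S)\geq c_0$.
\end{definition}

A superset of a $k$-seed is a $k$-seed, and every $k$-seed meets $[0,W_k/2]$. By Corollary \ref{c.glue}, $\Z$ is a $k$-seed.

For a configuration $\omega$ on $\LL$, let $\Phi_k(S,\omega)$ be the set of $m\in\Z$ such that an open path in $R_k$ joins $2S\times\{0\}$ to $(2m,T_k)$. A \emph{target} is a pair $(k',h)$ with $k'\in\{k,k-1\}$, $h\in\Z$ and $[2h,2h+W_{k'}]\subset[-\Lambda W_k,\Lambda W_k]$.

\begin{lemma}\label{l.free}
If $S$ is a $k$-seed and $(k',h)$ is a target, then
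\[
\P_{p_c}\big(\Phi_k(S,\omega)-h\text{ is a $k'$-seed}\big)\geq2\kappa .
\]
\end{lemma}
\begin{proof}
Let $S'$ be the set of $m$ such that $(2h+2m,T_k)$ is the end of a vertical crossing of $[2h,2h+W_{k'}]\times[0,T_k]$. Since $T_k+T_{k'}\leq3\Lambda2^{k'}$, independence and Corollary \ref{c.glue} give
\[
\E_{p_c}[\pi_{k'}(S')]=V(W_{k'},T_k+T_{k'})\geq2c_0 .
\]
As $\pi_{k'}\leq1$, the set $S'$ is a $k'$-seed with probability at least $c_0$. This event is increasing.

Three other increasing events have probability at least $c_0$: a vertical crossing of $R_k$ starting in $2S\times\{0\}$, a left-right crossing of $R_k$, and a right-left crossing of $R_k$. All four occur together with probability at least $c_0^4$. In that case Lemma \ref{l.switch} gives $S'+h\subset\Phi_k(S,\omega)$.
\end{proof}

\subsection*{Step 2: Meeting the other species}
Write each site as $x=Mi+r$ with $0\leq r<M$. We call $i$ its \emph{cell} and $r$ its \emph{lane}. Given a cell $i$ and a time $t$, the map
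\begin{equation}\label{e.chart}
(M(i+m)+r,\ t+s)\longmapsto(2m-3s,\ s)
\end{equation}
identifies the right edges of lane $r$ with the edges of $\LL$.

\begin{definition}
Lane $r$ is \emph{seeded} at cell $i$, for a set $A$ and at scale $k$, if $S_r=\{m:M(i+m)+r\in A\}$ is a $k$-seed. The set $A$ is \emph{$k$-good at $i$} if at least $\kappa M/2$ lanes are seeded.

A \emph{partner} of cell $i$ at time $t$ is an open path of $T_k$ left edges that starts at time $t$ from a site of $B_t$ whose cell lies in $[i+T_k/2,\,i+T_k]$.
\end{definition}

The reflection $x\mapsto-1-x$ sends cell $i$ to cell $-1-i$. Every notion introduced for right-movers is transferred to left-movers by this reflection. For instance, $B$ is $k$-good at $i$ if its mirror image is $k$-good at $-1-i$. Let $\mathcal F_t$ be generated by the initial configuration and the edges arriving at times at most $t$.

\begin{lemma}\label{l.partner}
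Suppose that $B_t$ is $k$-good at $g$ cells of $[i+T_k/2+W_k,\,i+T_k]$, at mutual distances at least $W_k$. Then, given $\mathcal F_t$, cell $i$ has a partner at time $t$ with probability at least $1-e^{-c_0g/2}$.
\end{lemma}
\begin{proof}
Choose a seeded lane at each of these cells. By the definition of a seed and \eqref{e.tv}, the associated column of width $W_k$ has a vertical crossing starting from $B_t$ with probability at least $c_0/2$. The $g$ columns are disjoint, and each such crossing is a partner.
\end{proof}

The next lemma is the only place where the interaction between the species helps.

\begin{lemma}\label{l.clone}
Condition on $\mathcal F_t$ and on the left edges between times $t$ and $t+T_k$. Suppose that $A_t$ is $k$-good at $i$ and that $i$ has a partner at time $t$. For each target $(k',h)$, there is an event of conditional probability at least $1-3e^{-\kappa^2M/8}$ on which $A_{t+T_k}$ is $k'$-good at $i+3T_k/2+h$. Given the conditioning, this event depends only on the right edges in the $M$ copies of $R_k$ defined by \eqref{e.chart}.
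\end{lemma}
\begin{proof}
Choose a partner by a deterministic rule. All its vertices are occupied by left-movers, whatever the right edges are. For a vertex $(y,s)$ of $R_k$, let $D(y,s)$ be its cell $i+(y+3s)/2$ minus the cell of the partner at time $t+s$. Along any edge, $D$ increases by $2$, $3$ or $4$. Call an edge \emph{early} if $D\leq-3$ at its starting point, and \emph{late} otherwise.

For large $k$ we have $\Lambda W_k+6\leq T_k$, so that $-3T_k/2\leq D\leq-3$ on the bottom of $R_k$. A path from the bottom to the top of $R_k$ therefore consists of some early edges followed by some late edges, with at least one of each. At the vertex where the two parts join, $-2\leq D\leq1$.

Let $\omega^{r,r'}$ be the configuration on $R_k$ that takes its early edges from lane $r$ and its late edges from lane $r'$. Consider a path from $2S_r\times\{0\}$ to the top of $R_k$ that is open in $\omega^{r,r'}$. Its early part is occupied by right-movers in lane $r$. At the junction, this right-mover is at most two cells away from the partner, hence at distance less than $3M$, so it is paired. It then fills its whole cell, and the late part of the path is occupied in lane $r'$. We conclude that
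\[
\Phi_k(S_r,\omega^{r,r'})\subset\{m:M(i+3T_k/2+m)+r'\in A_{t+T_k}\}.
\]
Let $E_{r,r'}$ be the event that $\Phi_k(S_r,\omega^{r,r'})-h$ is a $k'$-seed. Let $E$ be the event that, for some seeded lane $r$, the event $E_{r,r'}$ occurs for at least $\kappa M/2$ values of $r'$. On $E$, the set $A_{t+T_k}$ is $k'$-good at $i+3T_k/2+h$.

We estimate the probability of $E$ when the right edges have parameter $p_c$. Given all the early edges, the events $(E_{r,r'})_{0\leq r'<M}$ are independent and have a common probability $Z_r$, which depends only on the early edges of lane $r$. For a seeded lane, Lemma \ref{l.free} gives $\E[Z_r]\geq2\kappa$, so $Z_r\geq\kappa$ with probability at least $\kappa$. Some seeded lane thus has $Z_r\geq\kappa$, except with probability $(1-\kappa)^{\kappa M/2}\leq e^{-\kappa^2M/2}$. For the first such lane, the Chernoff bound shows that at least $\kappa M/2$ of the events $E_{r,r'}$ occur, except with probability $e^{-\kappa M/8}$. Finally, for large $k$, the error in \eqref{e.tv} is at most $e^{-\kappa^2M/8}$.
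\end{proof}

We now choose $M_0$ such that $15e^{-\kappa^2M_0/8}\leq\delta$, where $\delta$ is given by Theorem \ref{t.lss} for our $\Lambda$ and for the parameter $q$ of Theorem \ref{t.classical}(iii). From here on, $M\geq M_0$ is fixed.

\subsection*{Step 3: From one scale to the next}
Set $g_k=\lceil2^{\varepsilon k/10}\rceil$ and $\tau_k=(g_k^4+1)T_k$. The bound $w_n\leq n^{1-\varepsilon}/c$ implies that, for large $k$,
\begin{equation}\label{e.thin}
12\,g_k^5\,W_k\leq T_k .
\end{equation}

\begin{definition}
Let $X\geq0$ be an integer. A configuration $(A,B)$ is \emph{$(k,X)$-dense} if every interval of $g_k^2W_k$ cells contained in $[-X,X)$ contains a multiple of $W_k$ at which $A$ is $k$-good, and if the same is true of the mirror image of $B$.
\end{definition}

\begin{proposition}\label{p.scale}
There is $\beta>0$ such that the following holds for all large $k$, all $p\in[p_c-8^{-k},p_c]$, all $k'\in\{k,k-1\}$ and all $X\geq0$. If $(A_0,B_0)$ is $(k,X+10\tau_k)$-dense, then $(A_{\tau_k},B_{\tau_k})$ is $(k',X)$-dense with probability at least $1-(X+\tau_k)e^{-\beta g_k}$.
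\end{proposition}
\begin{proof}
We drop the index $k$ from $W_k$, $T_k$ and $g_k$, and set $L=g^4$. All definitions are made for right-movers and reflected for left-movers.

\paragraph{Blocks.} For $u\in\Z$ and $0\leq j\leq L+1$, let
\[
i(u,j)=uW+3jT/2,\qquad X_j=X+10(L+1-j)T .
\]
A \emph{block} is a pair $(u,j)$ with $j\leq L$. It sits at cell $i(u,j)$ and at time $jT$, and belongs to \emph{row} $j$. It is \emph{alive} if $A_{jT}$ is $k$-good at its cell, and \emph{inner} if $|i(u,j)|\leq X_j-2T$. By \eqref{e.thin} we have $4LW\leq T$, and hence
\begin{equation}\label{e.inner}
\text{if $|i(u,j)|\leq X_j$, then every block $(u',j')$ with $j'<j$ and $|u'-u|\leq4L$ is inner.}
\end{equation}
Row $j$ is \emph{covered} if any $4L$ consecutive blocks of this row whose cells lie in $[-X_j,X_j)$ include an alive one. Row $0$ is covered by assumption.

A block of row $j<L$ has the five targets $(k,lW)$ with $|l|\leq2$. They correspond to the blocks $(u+l,j+1)$, which we call its \emph{successors}. A block of row $L$ has the single target $(k',h)$, where $0\leq h<W_{k'}$ and $i(u,L+1)+h$ is a multiple of $W_{k'}$. These are indeed targets, because $\Lambda\geq6$ and $3W_{k'}\leq\Lambda W$. Declare a block \emph{open} if it is not alive, or has no partner, or if the events of Lemma \ref{l.clone} occur for all its targets.

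Condition on $\mathcal F_{jT}$ and on the left edges between times $jT$ and $(j+1)T$. Each block of row $j$ is then open with probability at least $1-\delta$. These events form a $\Lambda$-dependent sequence, because blocks with $|u-u'|>\Lambda$ use disjoint copies of $R_k$. The earlier rows are $\mathcal F_{jT}$-measurable. Applying Theorem \ref{t.lss} row after row, we see that the open blocks stochastically dominate independent site percolation with parameter $q$.

\paragraph{Three unlikely events.} A \emph{rightward path} is a sequence of open blocks $(u_j,j)_{0\leq j\leq L}$ with $u_{j+1}-u_j\in\{1,2\}$. A \emph{leftward path} is defined with $u_{j+1}-u_j\in\{-1,-2\}$. With either set of steps, and in either direction of time, the blocks form a portion of a copy of $\LL$. For each species, consider the following events.
\begin{enumerate}
\item[(a)] For some $j$, row $j$ is covered for the other species, but some inner block of row $j$ has no partner.
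\item[(b)] For some interval $[v,v+g^3]$ of inner blocks of row $0$, no leftward path starts from an alive block of this interval.
\item[(c)] For some interval $[v,v+g]$ of inner blocks of row $L$, no rightward path ends in this interval.
\end{enumerate}
Consider in (a) an inner block at cell $i$. The interval $[i+T/2+W,i+T]$ lies in $[-X_j,X_j)$. By \eqref{e.thin}, it contains the cells of $4Lg$ consecutive blocks of the other species. If the row is covered, at least $g$ of them are alive, so by Lemma \ref{l.partner} this block contributes at most $e^{-c_0g/2}$ to the probability of (a).

An interval as in (b) contains at least $g$ alive blocks, by the density assumption. By Theorem \ref{t.classical}(iii), each interval in (b) or (c) contributes at most $Ce^{-\gamma g}$.

Each row has at most $2X_0\leq20(X+\tau_k)$ inner blocks, and there are $g^4+1$ rows. Hence, with $\beta=\frac12\min(\gamma,c_0/2)$ and $k$ large, the probability that one of (a), (b), (c) occurs for one of the two species is at most $(X+\tau_k)e^{-\beta g}$. Assume from now on that none occurs.

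\paragraph{All rows are covered.} We argue by induction, for both species at once. Let $1\leq j\leq L$, and suppose that the rows below $j$ are covered. Since (a) fails, every inner block in these rows has a partner. Therefore, if such a block is alive and open, its five successors are alive.

Take blocks $u,\dots,u+4L-1$ of row $j$ with cells in $[-X_j,X_j)$. By \eqref{e.inner} and the failure of (b), a leftward path starts from an alive block of $[u+2L,u+2L+g^3]$. By \eqref{e.inner} again, it is inner in all rows below $j$, so its block in row $j$ is alive. This block lies in $[u,u+4L)$. Thus row $j$ is covered.

\paragraph{The final configuration is dense.} Let $I\subset[-X,X)$ be an interval of $g_{k'}^2W_{k'}$ cells. Since $g_{k'}\geq g/2$ and $W_{k'}\geq3W/\Lambda$, for large $k$ there is $v$ such that
\[
[\,i(v,L+1),\ i(v+g,L+1)+W_{k'}\,]\subset I .
\]
By \eqref{e.inner}, all blocks with $|u-v|\leq4L$ are inner, and so have partners. As (b) and (c) fail, there are a leftward path $(u'_j)$ that starts from an alive block of $[v,v+g^3]$, and a rightward path $(u_j)$ with $u_L\in[v,v+g]$. Both stay within distance $4L$ of $v$. In particular, all blocks of the leftward path are alive. Moreover,
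\[
u_0\leq v+g-L<v\leq u'_0,\qquad u'_L\leq v+g^3-L<v\leq u_L .
\]
Choose $j$ with $u_j<u'_j$ and $u_{j+1}\geq u'_{j+1}$. Then $-2\leq u_{j+1}-u'_j\leq1$, so $(u_{j+1},j+1)$ is a successor of $(u'_j,j)$. This block is therefore alive, and so are all later blocks of the rightward path.

The block $(u_L,L)$ is thus alive, open and has a partner. By the choice of its target, $A_{\tau_k}$ is $k'$-good at a multiple of $W_{k'}$ that lies in $I$. The same argument applies to left-movers.
\end{proof}

\subsection*{Step 4: Descending through all scales}
\begin{proof}[Proof of Theorem \ref{t.survival}]
Let $Y_{k_0}=g_{k_0}^2W_{k_0}$, and $Y_k=Y_{k-1}+10\tau_k$ for $k>k_0$. Since $\tau_k=O(2^{3k/2})$, we can fix $k_0$ so large that Proposition \ref{p.scale} applies for $k>k_0$, that $Y_k\leq4^k$ for $k\geq k_0$, and that $\sum_{k>k_0}4^ke^{-\beta g_k}\leq1/4$.

Let $K>k_0$ and $p\in[p_c-8^{-K},p_c]$, and start from a $(K,Y_K)$-dense configuration. Using the Markov property, apply Proposition \ref{p.scale} successively for $k=K,K-1,\dots,k_0+1$, with $k'=k-1$ and $X=Y_{k-1}$. At time $t_K=\tau_K+\dots+\tau_{k_0+1}$, the configuration is $(k_0,Y_{k_0})$-dense with probability at least $3/4$. In that case some lane is seeded at a cell of $[0,Y_{k_0})$. Hence
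\begin{equation}\label{e.descent}
\P_p\big(A_{t_K}\cap[0,2MY_{k_0})\neq\emptyset\big)\geq3/4 .
\end{equation}
The full configuration is $(K,X)$-dense for all $K$ and $X$. By translation invariance,
\[
\rho_{t_K}(p_c)\geq\rho_0:=\frac1{4MY_{k_0}} .
\]
Letting $K\to\infty$ gives $\rho(p_c)\geq\rho_0$.
\end{proof}

\section{Metastability below $p_c$}\label{s.meta}
For $p<p_c$, the extinction of Theorem \ref{t.extinction} is started by rare vacant intervals. The next result shows that their effect is felt only after a very long time.

\begin{theorem}\label{t.metastable}
Let $M\geq M_0$. There are $\rho_0,\alpha>0$ such that, for all $p<p_c$ close enough to $p_c$,
\[
\rho_t(p)\geq\rho_0\qquad\text{for all }t\leq\exp\big((p_c-p)^{-\alpha}\big).
\]
\end{theorem}
\begin{proof}
Keep the notation of Step 4. Let $K$ be the largest integer with $8^{-K}\geq p_c-p$, and let $N=\lceil e^{\beta g_K/3}\rceil$. Starting from the full configuration, apply Proposition \ref{p.scale} $N$ times with $k=k'=K$, taking $X=Y_K+10n\tau_K$ for $n=N-1,\dots,0$. The configuration at time $N\tau_K$ is $(K,Y_K)$-dense, except with probability at most
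\[
N(N+1)\,4^Ke^{-\beta g_K},
\]
which is less than $1/4$ when $p$ is close to $p_c$. Together with \eqref{e.descent}, this gives $\rho_{N\tau_K+t_K}(p)\geq\rho_0$. The density is nonincreasing in time, so $\rho_t(p)\geq\rho_0$ for all $t\leq N$. Since $g_K\geq\frac12(p_c-p)^{-\varepsilon/30}$, any $\alpha<\varepsilon/30$ works.
\end{proof}

\section{Perspectives}\label{s.persp}
We close with some questions that our method does not answer.
\begin{itemize}
\item For $M=1$ the species do not interact and the transition is continuous. Is it discontinuous for every $M\geq2$? We use large $M$ only to make a single meeting very likely to succeed, whereas many meetings are available at each scale.
\item The two-state automaton of Remark \ref{r.binary} is invariant under even translations only. Can an attractive automaton on $\{0,1\}^\Z$ that is invariant under all translations, and has a uniformly positive death probability, have a jump?
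\item Is there a counterpart in continuous time? A natural candidate is the symbiotic contact process in which one species gives birth only to the right and the other only to the left.
\item Mirror symmetry makes the two species critical at the same parameter. Can a jump in one dimension persist under perturbations that break this symmetry, or occur when no species drifts?
\item What is the best exponent $\alpha$ in Theorem \ref{t.metastable}, and can it be expressed through the critical exponents of oriented percolation?
\end{itemize}

\end{document}
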